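\documentclass[11pt]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lm}[theorem]{LEMMA}
\newtheorem{cl}[theorem]{COROLLARY}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\G}{\mathcal G}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\La}{\Lambda}
\newcommand{\om}{\omega}
\newcommand{\tle}{\trianglelefteq}
\newcommand{\pf}{\noindent{\bf Proof:} }
\def\d{{\rm d}}

\begin{document}

\title{\bf Monotone transport and the absence of fronts in a three dimensional binary fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The mean field free energy of a binary fluid has a unique planar front joining its two phases. We prove that in three dimensions the underlying particle system has no planar front, whatever the temperature and the activities. Under Dobrushin boundary conditions in a box of size $L$, the density profile has slope $O((\ln L)^{-1/2})$, as capillary wave theory predicts, and every limiting state is translation invariant. Moreover, a Gibbs state that is invariant under one non-zero translation is invariant under all translations. The results include the continuum Widom--Rowlinson model. The proofs use no expansion and no information about the pure phases.
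\end{abstract}

\centerline{Mathematics Subject Classification Numbers: 82B24, 82B21, 82B26, 60K35}

\section{Introduction}

\subsection{The interface problem}

Consider point particles of two species, $+$ and $-$, in $\R^3$, with activities $z_+,z_->0$ and inverse temperature $\beta$. Like particles do not interact, and unlike particles repel through an even potential $J$ with values in $[0,\infty]$. Put
$$K=1-e^{-\beta J}\ ,\qquad z=\max\{z_+,z_-\}\ .$$
We assume throughout that $K$ has finite total variation $\|\nabla K\|$, that $K(x)=0$ for $|x|>1/2$, and that $K(x)\ge\kappa$ for $|x|\le r_0$, with some $\kappa,r_0>0$. After a choice of the unit of length, this covers every non-trivial radial decreasing $J$ of finite range. When $K$ is the indicator function of a ball, one has the model of Widom and Rowlinson \cite{WR}. For $z_+=z_-$ large, the fluid has a phase rich in each species \cite{Ru,CCK,GH}.

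The mean field limit is obtained by replacing $J$ with $\epsilon J$ and $z_\pm$ with $z_\pm/\epsilon$, and sending $\epsilon$ to zero. The rescaled densities $m$ and $n$ are then governed by the functional
\begin{equation}\label{mf}
\int (m\ln m+n\ln n)\,\d x+\beta\iint J(x-y)m(x)n(y)\,\d x\,\d y\ .
\end{equation}
Carlen, Carvalho, Esposito, Lebowitz and Marra \cite{CCELM} showed by rearrangement that an optimal planar profile joining the two phases of (\ref{mf}) is monotone, and by displacement convexity that it is unique up to translation. This front is meant to describe the boundary between two phases of the fluid. However, (\ref{mf}) ignores fluctuations, and so the following question remains.

\medskip
\noindent$\bullet$ {\it Does the particle system itself have a front? If boundary conditions force an interface across a large box, does a density profile survive as the box grows?}

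\subsection{Monotone transport and the loss of fronts}

For three dimensional lattice systems at low temperature, the answer is yes. This was proved by Dobrushin \cite{Do} for the Ising model, and by Bricmont, Lebowitz, Pfister and Olivieri \cite{BLPO} for lattice versions of the present fluid. In the continuum, the capillary wave theory of Buff, Lovett and Stillinger \cite{BLS} predicts the opposite; see also \cite{Wer,Wee}. Long waves should spread an interface of size $L$ and surface tension $\sigma$ over a width of order $(\ln L/\beta\sigma)^{1/2}$, and this should happen at every temperature.

Such bounds are known for effective models in which the interface is a graph from the outset \cite{Ve}. Recently, Laslier and Lubetzky \cite{LL} obtained Gaussian free field fluctuations for tilted Ising interfaces at low temperature. For continuum particle systems, the Mermin--Wagner arguments of Fr\"ohlich and Pfister \cite{FP} and Richthammer \cite{Ri} give translation invariance in two dimensions. They do not suffice in three, where deforming the bulk of a box of size $R$ has a cost of order $R$. We know of no published proof of the capillary wave prediction for a continuum particle system in three dimensions.

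We shall show that the answer to the question is no, for all $\beta$, $z_+$ and $z_-$. There are two main results. The first, Theorem \ref{rough}, concerns boundary conditions outside $(-L,L)^3$ that are monotone in a direction $e$, such as those of Dobrushin. It implies that near the center of the box, the densities of the two species satisfy
\begin{equation}\label{slope}
|\rho_\pm(x+te)-\rho_\pm(x)|\le 11\,z\,|t|\sqrt{\frac{\Sigma}{\ln L}}\ ,\qquad{\rm where}\qquad \Sigma=z^3\|K\|_1\|\nabla K\|\ .
\end{equation}
The same bound holds for every bounded local observable, with its supremum norm in place of the prefactor $z$. For smooth $J$ in the mean field scaling, $\Sigma$ is of order $1/\epsilon$, which is the order of the surface tension given by (\ref{mf}). Thus (\ref{slope}) has the predicted dependence on both $L$ and $\epsilon$.

The second result, Theorem \ref{main}, assumes no monotonicity: {\it a Gibbs state on $\R^3$ with one non-zero period is invariant under all translations.} This excludes planar fronts, as well as crystalline, layered and columnar states. Combined with the first result, it shows that Dobrushin states are fully translation invariant. We do not treat states that have neither a period nor a direction of monotonicity, and we prove no upper bound on the width.

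The main idea is to translate a state by creating and destroying particles rather than by moving them. In Section 3 we show that this can be done with bounded rates, even for hard cores. For a monotone state, the most economical such transport only raises the excess of $+$ over $-$ particles. Its total flux in a cube of size $R$ is therefore the change in that excess, which is of order $R^2$ and not $R^3$. A cutoff then displaces the interface at a cost that is bounded on each length scale (Section 4), and different scales turn out to be orthogonal (Section 5). Sections 6 and 7 reduce periodic states to monotone ones, and so play the role of the rearrangement in \cite{CCELM}.

This plan is modeled on the proofs of De Giorgi's conjecture by Ghoussoub and Gui \cite{GG} in two dimensions, and by Ambrosio and Cabr\'e \cite{AC} in three, where monotonicity also yields an energy bound of surface order. The use of the dynamics is in the spirit of Helffer and Sj\"ostrand \cite{HS}, and Bochner identities such as (\ref{boch}) are known \cite{BCDP}. Section 6 combines the entropy estimate of \cite{FP}, the exchange of clusters between two copies of a system \cite{vdB,Sh}, and an idea of Aizenman, Kesten and Newman \cite{AKN}.

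\section{The order structure}

\subsection{Gibbs states and their marginals}

A particle is a pair $p=(x,s)$ with $x\in\R^3$ and $s=\pm1$. Integration in $\d p$ includes the sum over $s$, and $p\in\La$ means $x\in\La$. A configuration $\om$ is a locally finite collection of particles. For $q=(y,s')$, put $K(p,q)=K(x-y)1_{s\ne s'}$, and define
$$B(\om)=\prod_{\{p,q\}\subset\om}(1-K(p,q))\ ,\qquad B(\om,\xi)=\prod_{p\in\om,\,q\in\xi}(1-K(p,q))\ ,\qquad \lambda_p(\om)=z_sB(p,\om)\ .$$
We write $\La_R=(-R,R)^3$ and $D_pf(\om)=f(\om+p)-f(\om)$. A measurable function {\it lives in} $\La$ if it depends only on the particles in $\La$. It is {\it tame} if it is bounded by a polynomial in their number. Translation by $b$ is denoted by $\theta_b$. Given a unit vector $e$, we write $\mu_t=\theta_{-te}\mu$.

An {\it activity profile} $\alpha=(\alpha_+,\alpha_-)$ is a pair of bounded non-negative Borel functions such that the points within distance $1$ of both $\{\alpha_+>0\}$ and $\{\alpha_->0\}$ form a bounded set. Let $\gamma_\alpha$ be the probability measure with density proportional to $B$ with respect to the Poisson process of intensity $\alpha$. Only finitely many particles interact under it.

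A probability measure $\mu$ is {\it Gibbs in a cube} $V$ if, given the configuration $\xi$ outside $V$, the law inside is $\gamma_\alpha$ with $\alpha(p)=z_s1_V(x)B(p,\xi)$. We denote this conditional law by $\gamma_V^\xi$. A {\it Gibbs state} is Gibbs in every cube. Any $\gamma_\alpha$ with $\alpha_\pm=z_\pm$ on $V$ is Gibbs in $V$.

We use the following standard facts \cite{De,Pr}. Every Gibbs state is in a unique way a mixture of extremal ones, and these are trivial on the tail $\sigma$-algebra. If $\mu$ is Gibbs in $V$, the Georgii--Nguyen--Zessin identity
\begin{equation}\label{gnz}
\mu\Big(\sum_{p\in\om}F(p,\om-p)\Big)=\int\mu\big(\lambda_pF(p,\cdot)\big)\,\d p
\end{equation}
holds for all non-negative or integrable $F$ that vanish for $p\notin V$. In particular, the density in $V$ is $\rho_s(x)=\mu(\lambda_{(x,s)})$, the $n$-point densities in $V$ are at most $z^n$, and tame functions are integrable.

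Let $\mu$ be Gibbs in $\La_{R+1}$. Its marginal in $\La_R$ has density $B(\om)G_\mu(\om)$ with respect to $\sum_n\frac1{n!}\prod_{i=1}^nz_{s_i}\d p_i$, where
\begin{equation}\label{G}
G_\mu(\om)=\int 1_{\{\xi\cap\La_R=\emptyset\}}B(\om,\xi)\,\d\mu(\xi)\ .
\end{equation}
This formula defines $G_\mu$ for {\it every} finite configuration in $\La_R$, including those forbidden by a hard core. The probability that $\La_{R+1}$ is empty is at least $e^{-2z|\La_{R+1}|}$, and so
\begin{equation}\label{Gb}
e^{-2z|\La_{R+1}|}\le G_\mu\le1\ .
\end{equation}
Set $Q_\mu(p,\om)=G_\mu(\om+p)/G_\mu(\om)$. Then $Q_\mu\le1$, with equality for $p\in\La_{R-1}$. The marginal satisfies (\ref{gnz}) with $\lambda_p$ replaced by
\begin{equation}\label{ell}
\ell_p(\om)=\lambda_p(\om)Q_\mu(p,\om)\le z\ .
\end{equation}

If $\mu$ is an extremal Gibbs state, the backward martingale theorem shows that for each $\om$,
\begin{equation}\label{lim}
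\lim_{j\to\infty}G_{\gamma_{\La_j}^\xi}(\om)=G_\mu(\om)\qquad\mbox{for $\mu$-almost every $\xi$.}
\end{equation}
By Fubini's theorem and dominated convergence, for almost every $\xi$ the marginals of $\gamma^\xi_{\La_j}$ in $\La_R$ converge to that of $\mu$ in total variation.

\subsection{Comparison of marginals}

Write $\om\le\om'$ if $\om'$ contains the $+$ particles of $\om$, and $\om$ contains the $-$ particles of $\om'$. Note that $sB(p,\cdot)$ is increasing for each $p=(x,s)$. Write $\alpha\le\alpha'$ if $\alpha_+\le\alpha_+'$ and $\alpha_-\ge\alpha_-'$, and write $\mu\preceq\nu$ if $\mu(f)\le\nu(f)$ for all bounded increasing local $f$. We also need a relation of Holley type. We say that $\mu\tle\nu$ on $\La_R$ if
$$s\,Q_\mu(p,\om)\le s\,Q_\nu(p,\om')\qquad\mbox{for all $p=(x,s)$ and all $\om\le\om'$ in $\La_R$.}$$
The statement $\mu\tle\mu$ is not automatic; it is a form of the FKG condition.

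We recall the usual coupling of birth and death processes, as used in \cite{GK}. Given rates $0\le b_p(\om)\le\bar b$ on a bounded set, consider the generator
\begin{equation}\label{gen}
\LL f(\om)=\sum_{p\in\om}\big(f(\om-p)-f(\om)\big)+\int b_p(\om)D_pf(\om)\,\d p\ .
\end{equation}
A measure satisfying (\ref{gnz}) with $b_p$ in place of $\lambda_p$ is reversible. To construct the process, propose particles at rate $\bar b\,\d p$, each with a uniform mark in $[0,\bar b]$ and an exponential lifetime of mean one. Accept a proposal when its mark is less than $b_p$. Run two processes with the same proposals, and with the same lifetimes for their common initial particles. Then:

\medskip
\noindent(A) If their rates satisfy $s\,b_p(\om)\le s\,b'_p(\om')$ whenever $\om\le\om'$, the order is preserved.

\smallskip
\noindent(B) If their rates are the same and they start from $\om$ and $\om'$, they coincide after a time of mean at most $C(1+|\om|+|\om'|)$.
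\medskip

\noindent For (B), observe that they coincide as soon as no initial or proposed particle is alive. The number of these is a chain with constant arrival rate, in which each individual dies at rate one.

\begin{lm}\label{order}
(a) If $\alpha\le\alpha'$, and both profiles equal $(z_+,z_-)$ on $\La_{R+1}$, then $\gamma_\alpha\tle\gamma_{\alpha'}$ on $\La_R$.

\noindent(b) If $\mu\preceq\nu$ are extremal Gibbs states, then $\mu\tle\nu$ on every $\La_R$.
\end{lm}

\pf (a) Distant particles do not interact, so we may assume that both profiles have bounded support. By (\ref{G}),
$$Q_{\gamma_\alpha}(p,\om)=\int B(p,\xi)\,\d\gamma_{\alpha^\om}(\xi)\ ,\qquad{\rm where}\qquad \alpha^\om(q)=\alpha(q)1_{q\notin\La_R}B(q,\om)\ .$$
If $\om\le\om'$, then $\alpha^\om\le(\alpha')^{\om'}$. The corresponding measures are reversible for the rates $\alpha^\om(q)B(q,\cdot)$ and $(\alpha')^{\om'}(q)B(q,\cdot)$, and hence are stochastically ordered by (A) and (B). Since $sB(p,\cdot)$ is increasing, (a) follows.

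(b) Strassen's theorem, applied in cubes and followed by a weak limit, gives a coupling of $\mu$ and $\nu$ with $\xi\le\xi'$. By (a), $\gamma^\xi_{\La_j}\tle\gamma^{\xi'}_{\La_j}$ on $\La_R$ for $j\ge R+2$. For fixed $p$, $\om$ and $\om'$, pass to the limit using (\ref{lim}) and (\ref{Gb}). \qed

\section{Translation by births and deaths}

Let
$$\N f(\om)=\sum_{p\in\om}|f(\om)-f(\om-p)|\ ,\qquad w=z\|\nabla K\|\ .$$
The next lemma controls the effect of a translation on $f$ by the effect of deleting particles. The identity behind it is an exact counterpart of the differentiated Euler--Lagrange equation $m'=-\beta m\,(J*n')$ for (\ref{mf}).

\begin{lm}\label{trans}
Let $\mu$ be Gibbs in $\La_{R+3}$, and let $f$ be tame and live in $\La_R$. Then for $0\le t\le1$,
\begin{equation}\label{tr}
|\mu_t(f)-\mu(f)|\le w\int_0^t\mu_\tau(\N f)\,\d\tau\ .
\end{equation}
\end{lm}

\pf Truncating $f$ does not increase $\N f$, so it suffices to treat bounded $f$.

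Suppose first that $K$ is smooth, with range at most $1$. In this case we only use that $\mu$ is Gibbs in $\La_{R+2}$. Let $f$ be a smooth function, bounded together with its derivatives, of finitely many sums $\sum_{p\in\om}g_i(p)$, where the $g_i$ are smooth and compactly supported in $\La_R$. Let $\partial_p$ denote the derivative in the direction $e$ with respect to the position of $p$. We have
$$\partial_p\lambda_p(\om)=-\sum_{q\in\om}\partial_pK(p,q)\,\lambda_p(\om-q)\ .$$
Using (\ref{gnz}), integrating by parts, and using (\ref{gnz}) again,
\begin{align*}
\frac{\d}{\d\tau}\mu_\tau(f)&=-\int\mu_\tau(\lambda_p\,\partial_pD_pf)\,\d p=\int\mu_\tau\big((\partial_p\lambda_p)D_pf\big)\,\d p\\
&=-\iint\partial_pK(p,q)\,\mu_\tau\big(\lambda_p\lambda_q(D_pf+D_qD_pf)\big)\,\d p\,\d q\ .
\end{align*}
Since $K$ is even, $\partial_pK(p,q)$ is antisymmetric in $p$ and $q$, and the term with $D_qD_pf$ integrates to zero. Thus
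$$\mu_t(f)-\mu(f)=\int_0^t\!\!\int_{\La_R}\mu_\tau(\lambda_p\,v_p\,D_pf)\,\d p\,\d\tau\ ,\qquad v_p=-\int\partial_pK(p,q)\lambda_q\,\d q\ .$$
Both sides are continuous under bounded pointwise convergence of $f$. By the monotone class theorem, the identity holds for all bounded $f$ living in $\La_R$. Since $|v_p|\le w$, (\ref{gnz}) gives (\ref{tr}).

For general $K$, condition on the configuration outside $\La_{R+3}$. It then suffices to treat $\mu=\gamma_\alpha$, where $\alpha$ has bounded support and equals $(z_+,z_-)$ on $\La_{R+2}$. Keep $\alpha$ fixed, and replace $K$ by even mollifications that converge to $K$ almost everywhere. This does not increase $\|\nabla K\|$. The densities of the resulting measures with respect to the Poisson process converge boundedly and almost everywhere, so (\ref{tr}) passes to the limit. \qed

\medskip
In particular,
\begin{equation}\label{lip}
|\mu_t(f)-\mu(f)|\le C_R\,t\,\|f\|_\infty\ .
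\end{equation}
Now let $\mu$ be Gibbs in $\La_{R+4}$, and apply (\ref{lip}) to the integrand of (\ref{G}), which lives in $\La_{R+1}$. By (\ref{Gb}), there is a $t_R\in(0,1]$ such that $G_{\mu_\tau}\le2G_\mu$ for $0\le\tau\le t_R$. Therefore, for tame $f$ living in $\La_R$,
\begin{equation}\label{l1}
|\mu_t(f)-\mu(f)|\le2wt\,\mu(\N f)=2wt\int_{\La_R}\mu(\ell_p|D_pf|)\,\d p\ ,\qquad0\le t\le t_R\ .
\end{equation}
The size of $t_R$ will play no role.

\section{The cost of displacing a monotone state}

Throughout this section, $R\ge8$, $\mu$ is Gibbs in $\La_{R+4}$, $0<t\le t_R$, and
\begin{equation}\label{hyp}
\mu\tle\mu\qquad{\rm and}\qquad\mu\tle\mu_t\qquad{\rm on}\ \La_R\ .
\end{equation}
All configurations and integrals are restricted to $\La_R$. Let $\LL$ be the generator (\ref{gen}) with the rates $\ell_p$ of (\ref{ell}). For a bounded function $a_p$, let $\LL_a$ be obtained by multiplying the birth and death rates at $p$ by $a_p$. By (\ref{gnz}), for tame $f$ and $g$,
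\begin{equation}\label{ibp}
-\mu(g\,\LL_af)=\int a_p\,\mu(\ell_p\,D_pf\,D_pg)\,\d p\ .
\end{equation}
We denote the right side by $\E(f,g)$ when $a=1$.

The density of $\mu_t$ with respect to $\mu$ in $\La_R$ is the bounded function $h=G_{\mu_t}/G_\mu$. Since $h(\om+p)/h(\om)=Q_{\mu_t}(p,\om)/Q_\mu(p,\om)$, it is increasing by (\ref{hyp}), and
\begin{equation}\label{Dh}
D_ph=0\qquad{\rm for}\qquad p\in\La_{R-1}\ .
\end{equation}

We begin with the energy bound of surface order.

\begin{lm}\label{energy}
There is a tame function $u$ with $-\LL u=h-1$ and $\E(u,u)\le28\,zw\,t^2R^2$.
\end{lm}

\pf Let $P_T$ be the semigroup generated by $\LL$. Since $\mu(h)=1$, (B) gives $\int_0^\infty|P_Th(\om)-1|\,\d T\le C(1+|\om|)$. Hence
$$u=\int_0^\infty(P_Th-1)\,\d T$$
is tame, and $-\LL u=h-1$ by the backward equation. By (\ref{ibp}),
\begin{equation}\label{weak}
\E(u,f)=\mu_t(f)-\mu(f)\qquad\mbox{for all tame $f$.}
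\end{equation}
Because $\mu\tle\mu$, the rates $\ell_p$ satisfy the condition in (A). Thus $P_Th$ is increasing, and so is $u$. That is, $|D_pu|=sD_pu$ for $p=(x,s)$.

Let $M$ be the number of $+$ particles in $\La_R$ minus the number of $-$ particles there, so that $D_pM=s$. Applying (\ref{weak}) to $M$,
\begin{align*}
\int\mu(\ell_p|D_pu|)\,\d p&=\mu_t(M)-\mu(M)=\int_{\La_R+te}(\rho_+-\rho_-)\,\d x-\int_{\La_R}(\rho_+-\rho_-)\,\d x\\
&\le z\,|\La_R\,\triangle\,(\La_R+te)|\le14\,ztR^2\ .
\end{align*}
Applying (\ref{weak}) to $u$ itself, and then (\ref{l1}), we get $\E(u,u)=\mu_t(u)-\mu(u)\le2wt\cdot14\,ztR^2$. \qed

\medskip
We now cut off this transport near the boundary of the cube, and gain a factor $R^{-2}$.

\begin{theorem}\label{cost}
There is a tame function $X$ living in $\La_R$ such that

\smallskip
\noindent(i) $\mu(Xf)=\mu_t(f)-\mu(f)$ for every tame $f$ living in $\La_{R/2}$;

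\noindent(ii) $\mu(X)=\mu_t(X)=0$;

\noindent(iii) $\mu(X^2)\le56\,\Sigma\,t^2$, with $\Sigma$ as in (\ref{slope}).
\end{theorem}

\pf Let $\eta_p=\eta(x)$ equal $1$ on $\La_{R/2}$, vanish outside $\La_{R-2}$, and have Lipschitz constant at most $4/R$. Put $X=-\LL_\eta u$. Then (i) follows from (\ref{ibp}) and (\ref{weak}). Taking $g=1$ and $g=h$ in (\ref{ibp}), and using (\ref{Dh}), we get (ii).

To prove (iii), let
$$\ell_{pq}(\om)=\ell_p(\om)\ell_q(\om+p)=(1-K(p,q))\,\lambda_p(\om)\lambda_q(\om)\,\frac{G_\mu(\om+p+q)}{G_\mu(\om)}\ ,$$
which is symmetric in $p$ and $q$. For bounded $c$, the definition of $\LL_c$ gives
\begin{align*}
-D_p\LL_cu(\om)=c_pD_pu(\om)&+\sum_{q\in\om}c_qD_pD_qu(\om-q)-\int c_q\,\ell_q(\om+p)D_pD_qu(\om)\,\d q\\
&+\int c_q\big(\ell_q(\om)-\ell_q(\om+p)\big)D_qu(\om)\,\d q\ .
\end{align*}
Multiply by $a_p\ell_pD_pu$, and integrate in $\mu$ and in $p$. By (\ref{gnz}), the sum over $q$ contributes
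$$\iint a_pc_q\,\mu\big(\ell_{pq}(D_pu+D_pD_qu)D_pD_qu\big)\,\d p\,\d q\ .$$
Using (\ref{ibp}) on the left, we arrive at
\begin{equation}\label{boch}
\mu(\LL_au\,\LL_cu)=\int a_pc_p\,\mu\big(\ell_p(D_pu)^2\big)\,\d p+\iint a_pc_q\,\Gamma(p,q)\,\d p\,\d q\ ,
\end{equation}
where $\Gamma$ is the symmetric kernel
$$\Gamma(p,q)=\mu\big(\ell_{pq}(D_pD_qu)^2+(\ell_p\ell_q-\ell_{pq})D_pu\,D_qu\big)\ .$$
For $a=\eta^2$ and $c=1$, the left side of (\ref{boch}) vanishes, by $\LL u=1-h$, (\ref{ibp}) and (\ref{Dh}). Subtracting this case from the case $a=c=\eta$,
$$\mu(X^2)=-\frac12\iint(\eta_p-\eta_q)^2\,\Gamma(p,q)\,\d p\,\d q\ .$$
If $\eta_p\ne\eta_q$, then one of $p$ and $q$ is in $\La_{R-2}$, and so $\ell_p\ell_q-\ell_{pq}=K(p,q)\ell_p\ell_q$. Also, $(\eta_p-\eta_q)^2\le4/R^2$ wherever $K(p,q)\ne0$. Discarding the non-negative first term of $\Gamma$, we obtain
$$\mu(X^2)\le\frac2{R^2}\iint K(p,q)\,\mu\big(\ell_p\ell_q|D_pu||D_qu|\big)\,\d p\,\d q\le\frac{2z\|K\|_1}{R^2}\,\E(u,u)\ .$$
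Lemma \ref{energy} now gives (iii). \qed

\section{For monotone boundary conditions, the interface is rough}

Properties (i) and (ii) force the functions $X$ on different scales to be orthogonal. This is the source of the logarithm.

\begin{lm}\label{scales}
Let $r\ge4$ and $n\ge1$, and let $\mu$ be Gibbs in $\La_{2^nr+4}$. Suppose that $\mu\tle\mu_t$ on $\La_{2^kr}$ for all $0\le t\le1$ and $1\le k\le n$. Then for every bounded $f$ living in $\La_r$,
$$\limsup_{t\downarrow0}\frac{|\mu_t(f)-\mu(f)|}t\le\|f\|_\infty\sqrt{\frac{56\,\Sigma}n}\ .$$
\end{lm}

\pf For $t$ small enough, Theorem \ref{cost} applies with $R=2^kr$ for each $k=1,\dots,n$. Let $X_k$ be the resulting functions. If $j<k$, then $X_j$ lives in $\La_{2^{k-1}r}$, so (i) and (ii) give
$$\mu(X_kX_j)=\mu_t(X_j)-\mu(X_j)=0\ .$$
Hence $\bar X=\frac1n\sum_kX_k$ satisfies $\mu(\bar X^2)\le56\,\Sigma t^2/n$. By (i), $\mu_t(f)-\mu(f)=\mu(\bar Xf)$, and the Schwarz inequality concludes the proof. \qed

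\medskip
We call a profile $\alpha$ {\it monotone in the direction} $e$ if $\alpha\le\alpha(\cdot+te)$ for all $t\ge0$. The basic example, with $e=e_3$, is the Dobrushin boundary condition
\begin{equation}\label{dob}
\alpha_+=z_+1_{A}\ ,\qquad\alpha_-=z_-1_{-A}\ ,\qquad A=\La_L\cup\big((-L-1,L+1)^2\times[0,\infty)\big)\ .
\end{equation}
Here the upper half of $\La_L$ is surrounded by pure $+$ fluid, and the lower half by pure $-$ fluid. The dividing line on the side walls may be tilted, or replaced by any graph, without losing monotonicity.

\begin{theorem}\label{rough}
Let $\beta,z_+,z_->0$ be arbitrary, and let $L\ge10^4$. Suppose that $\alpha$ is monotone in the direction $e$ and equals $(z_+,z_-)$ on $\La_L$. Let $\mu=\gamma_\alpha$. Then for every bounded $f$ living in $\La_{\sqrt L}$, and all $|t|\le L/4$,
$$|\mu_t(f)-\mu(f)|\le11\,|t|\,\|f\|_\infty\sqrt{\frac\Sigma{\ln L}}\ .$$
In particular, (\ref{slope}) holds for these $t$ and all $x\in\La_{\sqrt L-1}$.
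\end{theorem}

\pf Take $r=\sqrt L$ and $n=\lfloor\log_2(\sqrt L/2)\rfloor$. Then $2^nr\le L/2$ and $n\ge\frac12\ln L$. We have $\mu_\tau=\gamma_{\alpha(\cdot+\tau e)}$. By Lemma \ref{order}(a), each $\mu_\tau$ with $|\tau|\le L/4$ satisfies the hypotheses of Lemma \ref{scales}. The function $\tau\mapsto\mu_\tau(f)$ is Lipschitz by (\ref{lip}), and its derivative is therefore bounded almost everywhere by $\|f\|_\infty(112\,\Sigma/\ln L)^{1/2}$. For the last statement, take $f=\lambda_{(x,\pm)}$. \qed

\medskip
The same argument applies directly in infinite volume.

\begin{cl}\label{mono}
If $\mu$ is an extremal Gibbs state and $\mu\preceq\mu_t$ for all $t\ge0$, then $\mu_t=\mu$ for all $t$.
\end{cl}

\pf By Lemma \ref{order}(b), Lemma \ref{scales} applies to every $\mu_\tau$, with $r$ and $n$ arbitrarily large. Thus for each bounded local $f$, the Lipschitz function $\tau\mapsto\mu_\tau(f)$ has zero derivative. \qed

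\section{The reduction to monotone states}

To remove the assumption of monotonicity, we need two estimates. The first says that translating a state along a tube of length $n$ costs entropy $o(n)$. The second says that two independent copies of one state are exponentially unlikely to cross each other in $n$ prescribed places.

\subsection{The entropy of a translation}

Let $H_T(\nu|\mu)$ denote the relative entropy of the marginals in a set $T$.

\begin{lm}\label{ent}
Let $\mu$ be a Gibbs state, $b\in\R^3$ and $r>0$. Let $T$ be the $r$-neighborhood of a segment of length $n$. Then $H_T(\theta_b\mu|\mu)\le Cn/\ln n$ for large $n$, with $C$ independent of $n$.
\end{lm}

\pf We follow \cite{FP}, after integrating out one species in order to smooth the interaction. Given the $-$ particles, the $+$ particles form a Poisson process of intensity $\lambda_{(x,+)}$, under both $\mu$ and $\theta_b\mu$. It therefore suffices to bound $H_{T'}(\theta_b\pi|\pi)$, where $\pi$ is the law of the $-$ particles and $T'$ is the $(r+1)$-neighborhood of the segment.

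Let $d(y)$ be the distance to the segment. Put $\eta(y)=\chi(\ln d(y)/\ln n)$, where $\chi$ is smooth, equals $1$ on $(-\infty,1/2]$, and vanishes on $[1,\infty)$. For large $n$ we have $|b|\,|\nabla\eta|\le1/2$, so that the maps $S_\tau(y)=y+\tau\eta(y)b$, $|\tau|\le1$, are $C^1$ diffeomorphisms. Moreover, $S_1\pi$ agrees with $\theta_b\pi$ in $T'$.

Take a cube $V$ containing the support of $\eta$. Given the $-$ particles outside $V$, those inside have density proportional to $e^{-U}$ with respect to the Poisson process of intensity $z_-$. Here
$$U(y)=z_+\int\Big[1-\prod_i(1-K(x-y_i))\Big]\,\d x\ ,$$
and $y=(y_i)$ lists the $-$ particles within distance $1$ of $V$. By a change of variables,
\begin{equation}\label{two}
H(S_1\pi|\pi)+H(S_{-1}\pi|\pi)=\pi\Big(U(S_1y)+U(S_{-1}y)-2U(y)-\sum_i\ln\big[1-(b\cdot\nabla\eta(y_i))^2\big]\Big)\ .
\end{equation}
The last term contributes at most $C\int|\nabla\eta|^2$.

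To bound the second difference of $U$, we may mollify $K$ in the definition of $U$, keeping $\pi$ fixed. The bound will be uniform, and the mollification is removed by dominated convergence. Let $\partial_i=b\cdot\nabla_{y_i}$. For $i\ne j$,
$$|\partial_i\partial_jU|\le z\,k(y_i-y_j)\ ,\qquad{\rm where}\qquad k=|b\cdot\nabla K|*|b\cdot\nabla K|\ .$$
The function $k$ vanishes outside the ball of radius $2$, and $\int k\le|b|^2\|\nabla K\|^2$. Since $U$ is translation invariant, $\sum_j\partial_i\partial_jU=0$. Hence
$$\frac{\d^2}{\d\tau^2}U(S_\tau y)=-\sum_{i<j}(\eta(y_i)-\eta(y_j))^2\,(\partial_i\partial_jU)(S_\tau y)\ .$$
The two-point density of $\pi$ is at most $z^2$, so the expectation of this expression is at most
$$z^3\iint(\eta(x)-\eta(x'))^2\,k(S_\tau x-S_\tau x')\,\d x'\,\d x\le C\int\sup_{|x'-x|\le4}|\nabla\eta(x')|^2\,\d x\ .$$
We have used that $|S_\tau x-S_\tau x'|\ge|x-x'|/2$, and that the Jacobian of $S_\tau$ is at least $1/2$.

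Finally, $\nabla\eta$ is supported in $\{\sqrt n\le d\le n\}$, where it is bounded by $C/(d\ln n)$. Thus the right side of (\ref{two}) is at most $Cn/\ln n$. Both terms on the left are non-negative, and the first dominates $H_{T'}(\theta_b\pi|\pi)$. \qed

\subsection{Two copies of a state seldom cross}

For a pair of configurations, write $[f]=f(\om)-f(\om')$. If $f$ and $g$ are increasing, a negative value of $[f][g]$ means that $\om$ lies above $\om'$ by one test and below it by the other.

\begin{lm}\label{cross}
Let $r,\delta>0$. There is a $c>0$ with the following property. Let $f$ and $g$ be increasing, bounded by $1$ in absolute value, and live in $\La_r$. Let $x_1,\dots,x_n$ be such that the cubes $x_k+\La_{r+1}$ are disjoint, and put $f_k=f\circ\theta_{-x_k}$ and $g_k=g\circ\theta_{-x_k}$. Then for every extremal Gibbs state $\mu$,
$$\mu\otimes\mu\Big(\sum_{k=1}^n[f_k][g_k]\le-\delta n\Big)\le3e^{-cn}\ .$$
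\end{lm}

\pf By the total variation convergence noted after (\ref{lim}), it suffices to prove the bound for $P=\gamma^\xi_V\otimes\gamma^\xi_V$, where $V$ is a sufficiently large cube and $\xi$ is arbitrary. Let $E$ denote the expectation under $P$, and put $\varepsilon=\delta/9$ and $\Delta_k=x_k+\La_r$.

\medskip
\noindent{\it Step 1: Clusters.} Let $\zeta=\om+\om'$. To $p=(x,s)\in\zeta$ assign the sign $\sigma_p=s$ if $p\in\om$, and $\sigma_p=-s$ if $p\in\om'$. Raising a sign raises $\om$ and lowers $\om'$, while reversing all signs exchanges $\om$ and $\om'$. Thus, given $\zeta$, the functions $[f_k]$ and $[g_k]$ are odd and increasing in $\sigma$.

Two unlike particles belong to the same copy exactly when their signs differ. Hence the weight of $(\zeta,\sigma)$ is the product over pairs of
\begin{equation}\label{pair}
1-K(p,q)1_{\sigma_p\ne\sigma_q}=\Big(1-\frac{K(p,q)}2\Big)+\frac{K(p,q)}2\,\sigma_p\sigma_q\ .
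\end{equation}
As in \cite{ES}, join each pair of equal signs by a bond, independently with probability $K(p,q)$. Let $\G$ be the $\sigma$-algebra generated by $\zeta$ and the bonds. Since (\ref{pair}) equals $1-K(p,q)+K(p,q)1_{\sigma_p=\sigma_q}$, the clusters carry independent fair signs given $\G$. It matters here that both copies have the same boundary condition.

Let $N_k$ be the number of particles of $\zeta$ in $x_k+\La_{r+1}$. Call $k$ {\it regular} if $N_k\le m_0$, and let $n_1$ count the other indices. Given both configurations outside this cube, $N_k$ has mean at most $4z|\La_{r+1}|$. We may therefore fix $m_0$ so large that
\begin{equation}\label{n1}
P(n_1\ge\varepsilon n)\le2^n\big(4z|\La_{r+1}|/m_0\big)^{\varepsilon n}\le e^{-n}\ .
\end{equation}
For a cluster $\mathcal C$, let $n(\mathcal C)$ be the number of regular $k$ such that $\mathcal C$ meets $\Delta_k$. Then $\sum_{\mathcal C}n(\mathcal C)\le m_0n$. Call $\mathcal C$ {\it long} if $n(\mathcal C)\ge m_1$, where $m_1$ will be chosen below. There are at most $m_0n/m_1$ long clusters. Let $n_2$ be the number of regular $k$ for which $\Delta_k$ meets at least two of them.

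\medskip
\noindent{\it Step 2: Long clusters rarely come close.} Fix an integer $m\ge2+8r/r_0$. For $p_1,\dots,p_m\in\Delta_k$, let $Z_k(p_1,\dots,p_m)$ be the weight of inserting these particles into $(\zeta,\sigma)$. That is, multiply their activities by the factors (\ref{pair}) of all pairs that contain a new particle, and sum over the $2^m$ choices of the new signs. With $N_k'$ the number of particles of $\zeta$ in $\Delta_k$, put
$$Y_k=1_{N_k\le m_0}\int_{\Delta_k^m}Z_k\,\d p_1\cdots\d p_m-1_{N_k\le m_0+m}\,N_k'(N_k'-1)\cdots(N_k'-m+1)\ .$$
This function depends only on $(\zeta,\sigma)$ in $x_k+\La_{r+1}$, and $|Y_k|\le C_0$ with $C_0$ independent of $m_1$. By $m$ applications of (\ref{gnz}), it has mean zero given $(\zeta,\sigma)$ outside $\Delta_k$. The $Y_k$ are thus bounded martingale differences, and $Y=\sum_kY_k$ satisfies
\begin{equation}\label{az}
Ee^{\vartheta Y}\le e^{\vartheta^2C_0^2n/2}\qquad\mbox{for all real $\vartheta$.}
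\end{equation}

Given $\zeta$, expand $Y_k$ in products of distinct signs. By (\ref{pair}), all coefficients are non-negative, except perhaps the constant term. We claim that if $k$ is regular, and $q\ne q'$ are particles of $\zeta$ in $\Delta_k$, then the coefficient of $\sigma_q\sigma_{q'}$ is at least a constant $c_0>0$ that does not depend on $m_1$.

Indeed, choose $j\in\{m-1,m\}$ so that the species can alternate along the chain $q,p_1,\dots,p_j,q'$. Place $p_1,\dots,p_j$ in $\Delta_k$, within $r_0/4$ of equally spaced points on the segment from $q$ to $q'$. The measure of these choices is bounded below, and consecutive particles are at distance at most $r_0$. In (\ref{pair}), select the second term for the links of the chain, and the first term for every other pair. The former are at least $\kappa/2$. The latter are at least $1/2$, and at most $m(m+m_0)$ of them differ from $1$. The resulting monomial is $\sigma_q\sigma_{q'}$, which proves the claim.

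Let $Y^0=E(Y|\G)$, and let $Y^+$ be the mean of $Y$ given $\G$ and given that every long cluster has the sign $+$. Under either conditioning, a product of signs has mean $0$ or $1$, and the second mean is at least the first. For $\sigma_q\sigma_{q'}$ with $q$ and $q'$ in different long clusters, the two means are $0$ and $1$. Therefore
$$Y^+-Y^0\ge c_0n_2\ .$$
On the other hand, by Jensen's inequality,
$$Ee^{-\vartheta Y^0}\le Ee^{-\vartheta Y}\qquad{\rm and}\qquad Ee^{\vartheta Y^+}\le2^{m_0n/m_1}Ee^{\vartheta Y}\ .$$
The Schwarz inequality and (\ref{az}) now give, for $\vartheta>0$,
$$Ee^{\vartheta c_0n_2/2}\le\exp\Big(n\Big[\frac{\vartheta^2C_0^2}2+\frac{m_0}{m_1}\Big]\Big)\ .$$
Take $\vartheta=c_0\varepsilon/(2C_0^2)$, put $c_1=c_0^2\varepsilon^2/(16C_0^2)$, and fix $m_1\ge m_0/c_1$. Then
\begin{equation}\label{n2}
P(n_2\ge\varepsilon n)\le e^{-c_1n}\ .
\end{equation}

\medskip
\noindent{\it Step 3: The remaining signs.} Condition on $\G$ and on the signs of the long clusters. Suppose that $\Delta_k$ meets at most one long cluster. The conditional means of $[f_k]$ and $[g_k]$ are then odd increasing functions of the sign of that cluster, and are zero if there is none. Their product is non-negative. By the Harris inequality for independent signs, so is the conditional mean of $[f_k][g_k]$.

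Consequently, the sum $S$ of $[f_k][g_k]$ over regular $k$ has conditional mean at least $-4n_2$. Reversing the sign of a cluster $\mathcal C$ changes $S$ by at most $8n(\mathcal C)$. The sum of $(8n(\mathcal C))^2$ over the clusters that are not long is at most $64m_0m_1n$. By the bounded differences inequality,
$$P(S\le-4n_2-\varepsilon n)\le\exp\Big(-\frac{\varepsilon^2n}{32m_0m_1}\Big)\ .$$
Outside this event and those in (\ref{n1}) and (\ref{n2}), we have $\sum_k[f_k][g_k]\ge S-4n_1>-9\varepsilon n=-\delta n$. \qed

\section{For Gibbs states, one period implies translation invariance}

We can now prove the second main result.

\begin{theorem}\label{main}
Let $\beta,z_+,z_->0$ be arbitrary, and let $\mu$ be a Gibbs state on $\R^3$ such that $\theta_a\mu=\mu$ for some $a\ne0$. Then $\mu$ is invariant under all translations, and so is almost every one of its extremal components.
\end{theorem}

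\pf Write $\mu=\int\nu\,\d W(\nu)$ with $\nu$ extremal. By uniqueness of this decomposition, $W$ is invariant under $\theta_a$. Fix $b\in\R^3$, and increasing functions $f$ and $g$ that live in some $\La_r$ and are bounded by $1$. Put
$$I_{f,g}(\nu)=(\nu\otimes\theta_b\nu)\big([f][g]\big)\ .$$
We first show that $I_{f,g}\ge0$ almost everywhere.

If not, the set $\{I_{f,g}<-2\delta\}$ has positive measure for some $\delta>0$. Let $a'$ be an integer multiple of $a$ so large that the cubes $ja'+\La_{r+1}$, $j\in\mathbb Z$, are disjoint. By the ergodic theorem, there is an extremal $\nu$ such that $I_{f,g}(\theta_{-ja'}\nu)<-2\delta$ for a set of positive integers $j$ of positive density. List these as $j_1<j_2<\cdots$, so that $j_n\le Cn$, and put $x_k=j_ka'$.

Let $A_n$ be the event in Lemma \ref{cross}. Under $\nu\otimes\theta_b\nu$, the sum $\sum_{k\le n}[f_k][g_k]$ is at least $-4n$ and has mean less than $-2\delta n$. Hence
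$$(\nu\otimes\theta_b\nu)(A_n)\ge\delta/4\ ,\qquad{\rm while}\qquad(\nu\otimes\nu)(A_n)\le3e^{-cn}\ .$$
The event $A_n$ depends only on the particles in a tube $T$ of fixed radius and of length $Cn$. The entropy inequality $H(P'|P)\ge P'(A)\ln(1/P(A))-\ln2$ gives, for large $n$,
$$H_T(\theta_b\nu|\nu)\ge\frac\delta4(cn-\ln3)-\ln2\ .$$
This contradicts Lemma \ref{ent}.

Next let $d_f(\nu)=\nu(f)-(\theta_b\nu)(f)$. Apply what we have just proved with $g\circ\theta_{ja}$ in place of $g$. For almost every $\nu$ and all integers $j$,
$${\rm Cov}_\nu(f,g\circ\theta_{ja})+{\rm Cov}_{\theta_b\nu}(f,g\circ\theta_{ja})+d_f(\nu)\,d_g(\theta_{ja}\nu)\ge0\ .$$
By tail triviality, both covariances tend to zero as $j\to\infty$. By Poincar\'e recurrence, for almost every $\nu$ there is a sequence $j\to\infty$ along which $d_g(\theta_{ja}\nu)\to d_g(\nu)$. Thus
\begin{equation}\label{sign}
d_f(\nu)\,d_g(\nu)\ge0\qquad\mbox{for almost every $\nu$.}
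\end{equation}

The exceptional set can be chosen independently of $f$, $g$ and $b\in\mathbb Q^3$. Indeed, for each integer $r$, the increasing functions that live in $\La_r$ and are bounded by $1$ form a separable subset of $L^1$ of the Poisson measure, and all Gibbs states have bounded local densities with respect to that measure. For $\nu$ outside the exceptional set, (\ref{sign}) says that for each rational $b$, either $\nu\preceq\theta_b\nu$ or $\theta_b\nu\preceq\nu$.

Fix such a $\nu$ and a coordinate vector $e$. After replacing $e$ by $-e$ if necessary, we have $\nu\preceq\nu_{1/j!}$ for infinitely many $j$. By transitivity, $\nu\preceq\nu_t$ for all rational $t\ge0$, and by (\ref{lip}), for all $t\ge0$. Corollary \ref{mono} shows that $\nu$ is invariant in the direction $e$. This holds for each coordinate direction, so almost every $\nu$ is translation invariant, and then so is $\mu$. \qed

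\medskip
We close by returning to the question in the introduction. Limits of states are taken on bounded local observables. Since local densities are uniformly bounded, the sequences below have limit points, and since the range is finite, these are Gibbs states.

\begin{cl}
For all $\beta,z_+,z_->0$, each of the following Gibbs states on $\R^3$ is invariant under all translations:

\smallskip
\noindent(a) any Gibbs state that is invariant, or merely periodic, along a plane;

\noindent(b) any limit as $L\to\infty$ of the Dobrushin states (\ref{dob}), or more generally of states as in Theorem \ref{rough} with a fixed direction $e$;

\noindent(c) any extremal Gibbs state that is stochastically monotone in some direction.
\end{cl}

\pf Each of these states has a non-zero period: by assumption in (a), by Theorem \ref{rough} in (b), and by Corollary \ref{mono} in (c). Apply Theorem \ref{main}. \qed

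\medskip
In particular, for every fixed value of the mean field parameter $\epsilon>0$, the densities in any infinite volume Dobrushin state are constant. The front of \cite{CCELM} therefore cannot be recovered from these states by sending $\epsilon$ to zero after the volume has been sent to infinity.

\end{document}
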